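\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\s}{\subseteq}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{Col}
\newcommand\axiomfont[1]{\textsf{\textup{#1}}}
\newcommand\zfc{\axiomfont{ZFC}}
\newcommand\ma{\axiomfont{MA}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{Q}{Question}

\title{Dense subsets of perfect ordered spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Maurice's problem of whether $\zfc$ provides a generalized Souslin line, that is,
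a perfect ordered space with no $\sigma$-closed-discrete dense subset.

Counterexamples of weight $\aleph_1$ were already known to be avoidable.
By specializing a tree while making promises about its reduced power, we eliminate the counterexamples of all sizes at once, starting from a supercompact cardinal.
In the resulting model, every perfectly normal non-archimedean space is metrizable, and so is every perfect ordered space with a point-countable base.
This answers questions of Nyikos and of Heath.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{generalized ordered space}, or \emph{GO-space}, is a linearly ordered set $(X,<)$ with a topology that contains the order topology and has a base of convex sets.
If the two topologies coincide, then $X$ is a \emph{linearly ordered space}.
A space is \emph{perfect} if each of its open sets is a countable union of closed sets.
Every subspace of a perfect GO-space is a perfect GO-space.
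A subset of a space is \emph{$\sigma$-closed-discrete} if it is a countable union of closed discrete sets.
A Hausdorff space is \emph{non-archimedean} if it has a base any two members of which are either disjoint or nested.

The trees in this paper may have any height and any width, and need not have a single root.
A tree $(T,<_T)$ is \emph{splitting} if every node has two incomparable extensions.
A subset of $T$ is \emph{special} if it is a countable union of antichains, and \emph{cofinal} if every node is $\le_T$ one of its members.
A \emph{path} is a downward-closed chain, possibly empty.

A Souslin line is hereditarily Lindel\"of. Hence it is perfect, and its closed discrete subsets are countable.
As it is not separable, it has no $\sigma$-closed-discrete dense subset.
By Solovay and Tennenbaum \cite{ST}, Souslin lines need not exist. Is there a substitute for them that exists outright?
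This has been asked in three forms, which are among the oldest problems on ordered spaces (see \cite{BL02}, \cite{BL07}, and also \cite{Tall}):
\begin{itemize}
\item (Maurice) Is there, in $\zfc$, a perfect GO-space with no $\sigma$-closed-discrete dense subset?
\item (Heath) Is there, in $\zfc$, a perfect non-metrizable GO-space with a point-countable base?
\item (Nyikos) Is there, in $\zfc$, a perfectly normal non-metrizable non-archimedean space?
\end{itemize}
The three problems are equivalent by work of Qiao and Tall \cite{QT}, who speak of \emph{generalized Souslin lines}.

Todor\v{c}evi\'c \cite{Tod} showed that if $\ma$ holds and there are no weak Kurepa trees, then there is no example of weight $\aleph_1$.
In the other direction, Qiao \cite{Qiao} showed that examples exist in various models of Martin's Axiom, so that the usual way of removing Souslin lines does not suffice.
To our knowledge, no model without examples was known. In this paper, we produce one.

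\begin{theorem}\label{main}
Suppose that $\kappa$ is a supercompact cardinal.

Then there is a proper forcing extension in which $2^{\aleph_0}=\aleph_2=\kappa$, and every perfect GO-space has a $\sigma$-closed-discrete dense subset.
\end{theorem}

We now describe the ingredients of the proof.
Its outline is that of the reflection method of Dow, Tall and Weiss \cite{DTW}:
destroy all small examples by an iteration, and show that a large example would give rise to a small one.
The trouble is that these two tasks work against each other.
To destroy an example $X$, one specializes a tree of intervals of $X$, and this gives $X$ a dense set which is a countable union of \emph{discrete} subspaces.
To reflect, one has to know that the very same forcing never gives $X$ a dense set which is a countable union of \emph{closed discrete} subspaces.
So the examples must be destroyed by making them imperfect, and in no other way.
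The following is what we shall preserve.

\begin{definition}
Suppose that $M\prec H_\chi$ is countable, and $F\in M$.
A function $k:F\cap M\rightarrow\omega$ is \emph{unbounded over $M$} if for every $g:F\rightarrow\omega$ in $M$, there is $y\in F\cap M$ with $g(y)<k(y)$.
\end{definition}

\begin{definition}\label{deftame}
A notion of forcing $\mathbb Q$ is \emph{tame} if for every large enough regular cardinal $\chi$, there is $a\in H_\chi$ satisfying the following. Whenever
\begin{itemize}
\item $M\prec H_\chi$ is countable, and $\mathbb Q,a,F\in M$;
\item $k:F\cap M\rightarrow\omega$ is unbounded over $M$; and
\item $p\in\mathbb Q\cap M$,
\end{itemize}
there is an $(M,\mathbb Q)$-generic condition $q\le p$ forcing that $k$ is unbounded over $M[\dot G]$.\footnote{By genericity, $q$ forces that $F\cap M[\dot G]=F\cap M$.
Taking $F=\omega$, we see that tame forcings are proper.}
\end{definition}

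Thus, we need a tame way to specialize trees. Ours resembles an idea from the work of Brodsky and Rinot \cite{BR} on reduced powers of Souslin trees.
They too face conflicting tasks: to seal the antichains of a tree $T$, and to put a cofinal branch into its reduced power $T^\omega/\mathcal U$.
Their solution is to construct the relevant elements of $T^\omega/\mathcal U$ along with $T$.
A commitment concerning such an element $[f]_{\mathcal U}$ binds only almost all of the nodes $f(n)$, so that any particular coordinate may be sacrificed to the other task.

Our forcing has a similar feature.
A condition will color finitely many nodes of $T$, and will also reserve colors for finitely many elements of the reduced power.
Reserving the color $i$ for $[f]_{\mathcal U}$ forbids its use on the nodes of $T$ that lie below $[f]_{\mathcal U}$.
If $f$ enumerates an antichain, then a stronger condition may sacrifice any particular coordinate, but the color $i$ stays available at $f(n)$ for almost all $n$.
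This leads to the following theorem of $\zfc$.

\begin{theorem}\label{specializing}
Suppose that $T$ is a tree with no uncountable chains.

Then there is a ccc notion of forcing $\mathbb S(T)$ that makes $T$ special and is tame.
Moreover, in Definition~\ref{deftame}, one may take $a=T$ and $q=p$.
\end{theorem}

\subsection{Organization of this paper}
Section~\ref{spaces} contains the topology. There, we show that a perfect GO-space with no $\sigma$-closed-discrete dense subset gives rise to an unbounded function that certifies the absence of such a subset.
In Section~\ref{trees}, we prove Theorem~\ref{specializing}.
In Section~\ref{iterations}, we show that tameness survives countable support iteration.
These three sections may be read independently. They are combined in Section~\ref{model}, where Theorem~\ref{main} is proved.

\subsection{Sample corollaries}
We record the solutions to the three problems, together with two further consequences.

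\begin{corollary}
If $\zfc$ is consistent with a supercompact cardinal, then each of the following is independent of $\zfc$:
\begin{enumerate}
\item Every perfect GO-space has a $\sigma$-closed-discrete dense subset;
\item Every perfect GO-space with a point-countable base is metrizable;
\item Every perfectly normal non-archimedean space is metrizable.
\end{enumerate}
\end{corollary}
\begin{proof}
It is classical that a Souslin line yields counterexamples to all three statements (see \cite{BL02}).
Clause~(1) holds in the model of Theorem~\ref{main}.
It implies Clause~(2), since a GO-space with a point-countable base and a $\sigma$-closed-discrete dense subset is metrizable \cite{BL84}.
It implies Clause~(3), since by \cite{QT}, a counterexample to Clause~(3) yields a perfect linearly ordered space with no $\sigma$-discrete dense subspace.
\end{proof}

Another old problem (see \cite{BL02}) asks whether perfect GO-spaces always embed into perfect linearly ordered spaces.

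\begin{corollary}
Relative to a supercompact cardinal, it is consistent that every perfect GO-space embeds topologically into a perfect linearly ordered space.
\end{corollary}
\begin{proof}
By Shi \cite{Shi}, every GO-space with a $\sigma$-closed-discrete dense subset admits such an embedding. Now apply Theorem~\ref{main}.
\end{proof}

The next corollary shows that a Souslin line can be killed and yet remain Lindel\"of.

\begin{corollary}
Every tree with no uncountable chains can be made special by a ccc forcing under which all first countable Lindel\"of $T_1$ spaces remain Lindel\"of.\footnote{In the extension, the old topology serves as a base.}
\end{corollary}
\begin{proof}
Force with $\mathbb S(T)$. Let $X$ be such a space, and for each $y\in X$, fix a decreasing local base $\langle U(y,n)\mid n<\omega\rangle$.
Given a name $\dot g$ for a function from $X$ to $\omega$, let $M\prec H_\chi$ be countable and contain all of these objects.
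For $x\in X\setminus M$ and $y\in X\cap M$, put $k_x(y)=\min\{n\mid x\notin U(y,n)\}$.
As $X$ is Lindel\"of, each $k_x$ is unbounded over $M$. By Theorem~\ref{specializing}, the trivial condition forces each $k_x$ to be unbounded over $M[\dot G]$.
So it forces that the countably many sets $U(y,\dot g(y))$, for $y\in X\cap M$, cover $X$.
\end{proof}

\section{Some theory of ordered spaces}\label{spaces}

Throughout, $\chi$ denotes a regular cardinal that is large relative to the objects under discussion.
When a GO-space is said to belong to a model, its order and its topology are meant to belong there as well.

\begin{definition}
A \emph{scheme} for a GO-space $X$ is a function $U$ on $X\times\omega$ such that for every $y\in X$,
$\langle U(y,n)\mid n<\omega\rangle$ is a $\s$-decreasing local base at $y$ consisting of convex open sets.
\end{definition}

A $G_\delta$ point of a GO-space has a countable local base. So every perfect GO-space admits a scheme.

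\begin{definition}
Suppose that $U$ is a scheme for $X$, and $M\prec H_\chi$ is countable, with $X,U\in M$.
We say that $M$ \emph{captures} a point $x\in X$ if for every $g:X\rightarrow\omega$ in $M$, there is $y\in X\cap M$ with $x\in U(y,g(y))$.
\end{definition}

For $x\in X\setminus M$, define $k_x:X\cap M\rightarrow\omega$ by
\[
k_x(y)=\min\{n<\omega\mid x\notin U(y,n)\}.
\]
Then $M$ captures $x$ iff $k_x$ is unbounded over $M$.

\begin{lemma}\label{near}
Suppose that $X$ is a GO-space with a scheme $U$ and a $\sigma$-closed-discrete dense subset.

If $M\prec H_\chi$ is countable and $X,U\in M$, then every point captured by $M$ is in the closure of $X\cap M$.
\end{lemma}
\begin{proof}
Fix in $M$ a sequence $\langle D_n\mid n<\omega\rangle$ of closed discrete sets whose union $D$ is dense.
Towards a contradiction, suppose that $M$ captures $x$, and that $W$ is a convex open neighborhood of $x$ disjoint from $X\cap M$.

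\begin{claim}
For every $d\in D\cap W$, there is a convex open set $O\in M$ with $x\in O$ and $d\notin O$.
\end{claim}
\begin{proof}
Say $d\in D_n$. Pick $g\in M$ such that $U(y,g(y))\cap D_n\s\{y\}$ for all $y\in X$.
Pick $y\in X\cap M$ for which $O=U(y,g(y))$ contains $x$. As $d\notin M$, we have $d\neq y$, and hence $d\notin O$.
\end{proof}

By recursion over $i<3$, pick $d_i\in D\cap W\cap\bigcap_{j<i}O_j$, and then a convex open set $O_i\in M$ with $x\in O_i$ and $d_i\notin O_i$.
No $d_i$ is equal to $x$, so two of them lie on the same side of $x$. By symmetry, assume that $i<j$ and $d_i,d_j<x$.
By convexity, all of $O_i$ lies above $d_i$, and all of $O_j$ lies above $d_j$. Thus the set
\[
\{z\in O_i\mid z<v\text{ for all }v\in O_j\}
\]
contains $d_j$. As this set belongs to $M$, it has an element $z\in M$. But then $d_i<z<x$, so that $z\in W\cap M$. This is a contradiction.
\end{proof}

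We now work towards a converse for perfect spaces. The next lemma uses the familiar partition tree of an ordered space; compare \cite{Tod} and \cite{QT}.

\begin{lemma}\label{partition}
Suppose that $X$ is a perfect GO-space with no $\sigma$-closed-discrete dense subset.

Then there is a family $\mathcal T$ of nonempty open sets such that $(\mathcal T,\supsetneq)$ is a splitting tree with a single root, $|\mathcal T|\le|X|$, and:
\begin{enumerate}
\item incomparable members of $\mathcal T$ are disjoint;
\item every nonempty open subset of a member of $\mathcal T$ includes a member of $\mathcal T$;
\item for every $I\in\mathcal T$, every countable $C\s X$, and every sequence $\langle A_n\mid n<\omega\rangle$ of antichains of $\mathcal T$,
there is $J\in\mathcal T$ with $J\s I\setminus C$ that includes no member of $\bigcup_{n<\omega}A_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an open set \emph{small} if it has a dense subset that is a countable union of discrete subspaces.

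\begin{claim}
There is a nonempty convex open set $X_0$ with no nonempty small open subset.
\end{claim}
\begin{proof}
Let $\mathcal O$ be a maximal disjoint family of nonempty small open sets. Then $\bigcup\mathcal O$ is small.

Note that every discrete subspace $D$ of $X$ is $\sigma$-closed-discrete.
Indeed, $\overline D\setminus D$ is closed, so its complement is a union of closed sets $F_n$, for $n<\omega$, and each $D\cap F_n=\overline D\cap F_n$ is closed and discrete.
It follows that $\bigcup\mathcal O$ is not dense. By the maximality of $\mathcal O$, any nonempty convex open set disjoint from $\bigcup\mathcal O$ will do.
\end{proof}

In particular, every nonempty open subset of $X_0$ is infinite. We define disjoint families $\mathcal T_\alpha$ of nonempty convex open sets, starting with $\mathcal T_0=\{X_0\}$.

$\blacktriangleright$ Given $\mathcal T_\alpha$, pick for each $I\in\mathcal T_\alpha$ a point $z_I\in I$ that is not an endpoint of $I$.
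Let $\mathcal T_{\alpha+1}$ consist of the sets $\{z\in I\mid z<z_I\}$ and $\{z\in I\mid z>z_I\}$, for $I\in\mathcal T_\alpha$.

$\blacktriangleright$ For a limit $\alpha$, let $\mathcal T_\alpha$ consist of all nonempty interiors of sets of the form $\bigcap_{\beta<\alpha}I_\beta$, where $I_\beta\in\mathcal T_\beta$ for all $\beta<\alpha$.

For $\beta<\alpha$, each member of $\mathcal T_\alpha$ is included in a unique $I\in\mathcal T_\beta$, and omits $z_I$.
Consequently, $I\mapsto z_I$ is injective, and $\mathcal T_\alpha$ is eventually empty.
So $\mathcal T=\bigcup_\alpha\mathcal T_\alpha$ is a splitting tree of size $\le|X|$ satisfying Clause~(1).

\begin{claim}
If $W$ is a nonempty convex open subset of some $I\in\mathcal T$, then there is $J\in\mathcal T$ with $z_J\in W\s J\s I$.
\end{claim}
\begin{proof}
Otherwise, an induction shows that $W$ is included in a member of every level above that of $I$, whereas the levels are eventually empty.
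\end{proof}

To verify Clause~(2), let $W\s X_0$ be nonempty, convex and open. Pick $I\in\mathcal T$ with $z_I\in W\s I$.
By symmetry, we may assume that $W'=\{z\in W\mid z>z_I\}$ is nonempty.
Pick $J\in\mathcal T$ with $z_J\in W'\s J\s\{z\in I\mid z>z_I\}$.
Then $\{z\in J\mid z<z_J\}$ is a member of $\mathcal T$ that lies between $z_I$ and $z_J$, and hence inside $W$.

To verify Clause~(3), note that by Clause~(1), the set $E=C\cup\{z_K\mid K\in\bigcup_{n<\omega}A_n\}$ is a countable union of discrete subspaces.
As $I$ is not small, $E\cap I$ is not dense in $I$. By Clause~(2), there is $J\in\mathcal T$ with $J\s I\setminus E$, and this $J$ is as required.
\end{proof}

By Clause~(3), the tree $\mathcal T$ has no special cofinal subset. This gives the following, which is essentially the argument of \cite{Tod}.

\begin{corollary}\label{small}
Suppose that every splitting tree of size $\le\aleph_1$ has a special cofinal subset.

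Then every perfect GO-space of size $\le\aleph_1$ has a $\sigma$-closed-discrete dense subset.
\end{corollary}

\begin{lemma}\label{far}
Suppose that $X$ is a perfect GO-space with no $\sigma$-closed-discrete dense subset, and $U$ is a scheme for $X$.

Then for every $a\in H_\chi$, there is a countable $M\prec H_\chi$, with $X,U,a\in M$, that captures a point outside the closure of $X\cap M$.
\end{lemma}
\begin{proof}
Let $\mathcal T$ be given by Lemma~\ref{partition}. Say that $J\in\mathcal T$ \emph{decides} a maximal antichain $A$ of $\mathcal T$ if $J$ is included in a member of $A$.
This member is unique, and we denote it by $A(J)$.
Every node is comparable with some member of $A$. So, by Lemma~\ref{partition}(3), given $I\in\mathcal T$ and countably many maximal antichains, there is $J\s I$ in $\mathcal T$ that decides them all.

By recursion over $n<\omega$, we define a maximal antichain $A_n$, and countable models $M^n_I\prec H_\chi$ for $I\in A_n$.
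Let $A_0$ consist of the root, and let the corresponding model contain $X$, $U$, $a$ and $\mathcal T$.
Given $I\in A_n$, let $B_I$ be maximal among the antichains of nodes $J\s I$ that decide all maximal antichains belonging to $M^n_I$.
For each $J\in B_I$, pick a countable $M^{n+1}_J\prec H_\chi$ that includes
\[
M^n_I\cup\{A(J)\mid A\in M^n_I\text{ is a maximal antichain of }\mathcal T\}.
\]
Then $A_{n+1}=\bigcup_{I\in A_n}B_I$ is again a maximal antichain.

Pick $J\in\mathcal T$ that decides every $A_n$, and write $I_n=A_n(J)$.
Then $I_{n+1}\in B_{I_n}$ for all $n$, so that the models $M^n_{I_n}$ form an increasing chain. Let $M$ be their union.
Then $J$ decides every maximal antichain $A\in M$, and moreover $A(J)\in M$.
By Lemma~\ref{partition}(3), we may shrink $J$ so that it is disjoint from $X\cap M$. Pick $x\in J$. Then $x$ is not in the closure of $X\cap M$.

To see that $M$ captures $x$, let $g:X\rightarrow\omega$ be in $M$.
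By Lemma~\ref{partition}(2), the nodes that are included in a set of the form $U(y,g(y))$ are cofinal in $\mathcal T$.
So there is a maximal antichain $A\in M$ consisting of such nodes.
As $A(J)\in M$, there is $y\in X\cap M$ with $A(J)\s U(y,g(y))$. In particular, $x\in U(y,g(y))$.
\end{proof}

\section{Specializing a tree along with its reduced power}\label{trees}

Throughout this section, $T$ is a tree with no uncountable chains, and $\mathcal U$ is a nonprincipal ultrafilter over $\omega$.
The phrase ``for almost all $n$'' refers to $\mathcal U$.
For a function $f:\omega\rightarrow T$ and a sequence $\langle b_n\mid n<\omega\rangle$ of paths, let
\begin{align*}
\tr(f)&=\{s\in T\mid s\le_T f(n)\text{ for almost all }n\},\\
\lim\nolimits_n b_n&=\{s\in T\mid s\in b_n\text{ for almost all }n\}.
\end{align*}
Both sets are paths. The first, the \emph{trace} of $f$, consists of the nodes of $T$ lying below $[f]_{\mathcal U}$ in the reduced power.\footnote{Unlike in \cite{BR}, the values of $f$ are not required to come from a single level.}
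Reserving a color for $[f]_{\mathcal U}$ affects only the trace of $f$, so it is the trace that a condition will record.

\begin{definition}
The conditions of $\mathbb S(T)$ are the pairs $p=(c_p,B_p)$ such that:
\begin{enumerate}
\item $c_p$ is a finite partial function from $T$ to $\omega$, and $c_p(s)\neq c_p(t)$ for all $s<_T t$ in its domain;
\item $B_p$ is a finite set of pairs $(i,b)$, where $i<\omega$ and $b$ is a path;
\item if $(i,b)\in B_p$ and $t\in b\cap\dom(c_p)$, then $c_p(t)\neq i$.
\end{enumerate}
We let $q\le p$ iff $c_q\supseteq c_p$ and $B_q\supseteq B_p$.
\end{definition}

Thus, $p$ and $q$ are compatible iff $(c_p\cup c_q,B_p\cup B_q)$ is a condition.

\begin{fact}[\cite{BMR}]\label{bmr}
For every tree with no uncountable chains, the finite partial functions from the tree to $\omega$ that are injective on chains form a ccc poset under reverse inclusion.
\end{fact}

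\begin{lemma}\label{ccc}
$\mathbb S(T)$ is ccc, and it forces that $T$ is special.
\end{lemma}
\begin{proof}
Form a tree $T^*$ by adding to $T$, for every $i<\omega$ and every path $b$, a new maximal node $(i,b)$ whose set of predecessors is $b$.
Then $T^*$ has no uncountable chains. Identify a condition $p$ with the partial function on $T^*$ that extends $c_p$ by sending each $(i,b)\in B_p$ to $i$.
This function is injective on chains, and two conditions are compatible iff the union of the two functions is a function that is injective on chains.
So $\mathbb S(T)$ is ccc, by Fact~\ref{bmr}.

Any node may be added to $\dom(c_p)$, by giving it a color that appears in neither $c_p$ nor $B_p$.
Hence the generic coloring is total, and its fibers are antichains.
\end{proof}

We shall need to compare conditions that look alike.

\begin{definition}
A \emph{shape} is a triple $\sigma=(c,\langle i_l\mid l<m\rangle,\langle j_l\mid l<m'\rangle)$, where $c$ is a finite partial function from $T$ to $\omega$,
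and the other two entries are finite sequences of natural numbers.

A \emph{realization} $r$ of $\sigma$ consists of distinct nodes $\langle t_l(r)\mid l<m\rangle$ from $T\setminus\dom(c)$ and of paths $\langle b_l(r)\mid l<m'\rangle$ such that
\[
p(r)=\bigl(c\cup\{(t_l(r),i_l)\mid l<m\},\ \{(j_l,b_l(r))\mid l<m'\}\bigr)
\]
is a condition. We say that $r$ \emph{avoids} a set $Z\s T$ if $t_l(r)\notin Z$ for all $l<m$.
\end{definition}

The next lemma is the reason for having the second coordinate in a condition.
Ultrafilter limits of conditions have long been used to avoid adding dominating reals (see \cite{Miller}, \cite{GMS}).
Here, we obtain limits only for those sequences that run along antichains.

\begin{lemma}\label{limit}
Suppose that $\langle r_n\mid n<\omega\rangle$ is a sequence of realizations of a shape $\sigma$ as above,
and that for every $l<m$, the nodes $\langle t_l(r_n)\mid n<\omega\rangle$ are pairwise incomparable.

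Then there is a condition $q$ such that every $q'\le q$ is compatible with $p(r_n)$ for almost all $n$.
\end{lemma}
\begin{proof}
For $l<m$, define $f_l:\omega\rightarrow T$ by $f_l(n)=t_l(r_n)$. Put
\[
q=\bigl(c,\ \{(i_l,\tr(f_l))\mid l<m\}\cup\{(j_l,\lim\nolimits_n b_l(r_n))\mid l<m'\}\bigr).
\]
Let $s\in\dom(c)$. If $s\in\tr(f_l)$, then $s<_T t_l(r_n)$ for some $n$, and hence $c(s)\neq i_l$.
If $s\in\lim_n b_l(r_n)$, then $s\in b_l(r_n)$ for some $n$, and hence $c(s)\neq j_l$. So $q$ is a condition.

Let $q'\le q$. As $c\s c_{q'}$, the conditions $q'$ and $p(r_n)$ can be incompatible only for one of the following reasons.

$\blacktriangleright$ For some $l<m$ and $s\in\dom(c_{q'})$, we have $f_l(n)\le_T s$.
As $f_l$ enumerates an antichain, for given $l$ and $s$ this happens for at most one $n$.

$\blacktriangleright$ For some $l<m$ and $(i,b)\in B_{q'}$, we have $f_l(n)\in b$.
Again, for given $l$ and $b$ this happens for at most one $n$.

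$\blacktriangleright$ For some $l<m$ and $s\in\dom(c_{q'})$ with $c_{q'}(s)=i_l$, we have $s<_T f_l(n)$.
As $(i_l,\tr(f_l))\in B_{q'}$, such a node $s$ is not in $\tr(f_l)$. So, for given $l$ and $s$, this fails for almost all $n$.

$\blacktriangleright$ For some $l<m'$ and $s\in\dom(c_{q'})$ with $c_{q'}(s)=j_l$, we have $s\in b_l(r_n)$.
As $(j_l,\lim_n b_l(r_n))\in B_{q'}$, for given $l$ and $s$ this also fails for almost all $n$.

There are finitely many instances altogether, so for almost all $n$, none of them occurs.
\end{proof}

\begin{lemma}\label{bound}
Suppose that $\sigma$ is a shape, and $\dot\nu$ is an $\mathbb S(T)$-name for a natural number.

Then there are $n<\omega$ and a countable $Z\s T$ such that $p(r)\nVdash\dot\nu>n$ for every realization $r$ of $\sigma$ that avoids $Z$.
\end{lemma}
\begin{proof}
Suppose not. For $n<\omega$ and a countable $Z\s T$, let $R(n,Z)$ be the set of all realizations $r$ of $\sigma$ that avoid $Z$ and satisfy $p(r)\Vdash\dot\nu>n$.
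These sets are nonempty, and they decrease as $n$ and $Z$ increase.
So there is an ultrafilter $\mathcal W$ over the set of realizations of $\sigma$ that contains all of them. For $l<m$, put
\[
e_l=\{s\in T\mid\{r\mid s\le_T t_l(r)\}\in\mathcal W\}.
\]
Any two members of $e_l$ have a common extension. So $e_l$ is a chain, and $E=\bigcup_{l<m}e_l$ is countable.

We now pick realizations $r_n$ that avoid $E$, by recursion over $n<\omega$. Given $\langle r_{n'}\mid n'<n\rangle$, consider the countable set
\[
Z_n=E\cup\{s\in T\mid s\le_T t_l(r_{n'})\text{ for some }l<m\text{ and }n'<n\}.
\]
For all $l<m$ and $n'<n$, we have $t_l(r_{n'})\notin e_l$, so that $\{r\mid t_l(r_{n'})\not\le_T t_l(r)\}\in\mathcal W$.
Pick $r_n\in R(n,Z_n)$ that belongs to all of these finitely many sets.
Then $t_l(r_n)$ is incomparable with $t_l(r_{n'})$ for all $l<m$ and $n'<n$.

Let $q$ be given by Lemma~\ref{limit}. Pick $q'\le q$ and $n^*<\omega$ with $q'\Vdash\dot\nu=n^*$.
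Then $q'$ is compatible with $p(r_n)$ for some $n\ge n^*$, while $p(r_n)\Vdash\dot\nu>n$. This is a contradiction.
\end{proof}

Lemma~\ref{bound} plays the role that endowments play in \cite{DTW}.
The exceptional set $Z$ is harmless, as it will be absorbed by the model, much as in the analysis of specializing forcings by Chodounsk\'y and Zapletal \cite{CZ}.

\begin{proof}[Proof of Theorem~\ref{specializing}]
Let $M\prec H_\chi$ be countable, with $T,F\in M$, and let $k:F\cap M\rightarrow\omega$ be unbounded over $M$.
By Lemma~\ref{ccc}, $\mathbb S(T)$ makes $T$ special, and all of its conditions are $(M,\mathbb S(T))$-generic.
So it suffices to show that for every name $\dot g\in M$ for a function from $F$ to $\omega$, and every condition $p$ (in $M$ or not),
there are $p'\le p$ and $y\in F\cap M$ with $p'\Vdash\dot g(y)<k(y)$.

Let $c=c_p\restriction M$. By enumerating $\dom(c_p)\setminus M$ and $B_p$, we may write $p=p(r)$, where $r$ is a realization of a shape $\sigma$ whose first entry is $c$.
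Then $\sigma\in M$, and $r$ avoids $T\cap M$.

By elementarity, there is in $M$ a function $y\mapsto(g(y),Z_y)$, defined on $F$, such that $g(y)$ and $Z_y$ witness Lemma~\ref{bound} for $\sigma$ and $\dot g(y)$.
Pick $y\in F\cap M$ with $g(y)<k(y)$.
As $Z_y$ is a countable element of $M$, it is a subset of $M$, and hence $r$ avoids it.
Therefore $p\nVdash\dot g(y)>g(y)$. That is, some $p'\le p$ forces that $\dot g(y)\le g(y)<k(y)$.
\end{proof}

\section{Iterations of tame forcings}\label{iterations}

The unboundedness of $k$ against a given function is witnessed by a single value of that function. This makes the remaining preservation arguments short.

\begin{lemma}\label{easy}
Every countable notion of forcing is tame, and so is every $\sigma$-closed one.
\end{lemma}
\begin{proof}
Let $\mathbb Q$, $M$, $F$ and $k$ be as in Definition~\ref{deftame}.

\begin{claim}
For every $p\in\mathbb Q\cap M$ and every name $\dot g\in M$ for a function from $F$ to $\omega$, there are $p'\le p$ in $M$ and $y\in F\cap M$ with $p'\Vdash\dot g(y)<k(y)$.
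\end{claim}
\begin{proof}
Pick in $M$ a function $y\mapsto(p^y,g(y))$ such that $p^y\le p$ and $p^y\Vdash\dot g(y)=g(y)$ for all $y\in F$.
Then pick $y\in F\cap M$ with $g(y)<k(y)$, and let $p'=p^y$.
\end{proof}

$\blacktriangleright$ If $\mathbb Q$ is countable, then $\mathbb Q\s M$ and every condition is $(M,\mathbb Q)$-generic.
By the claim and density, every condition forces that $k$ is unbounded over $M[\dot G]$.

$\blacktriangleright$ If $\mathbb Q$ is $\sigma$-closed, then, below a given $p\in\mathbb Q\cap M$, construct a decreasing $\omega$-sequence in $\mathbb Q\cap M$
that enters every dense open set in $M$ and applies the claim to every relevant name in $M$. Any lower bound is as required.
\end{proof}

The next proof adds one step to the usual proof that properness is preserved, for which we follow \cite[\S2]{Abraham}.
It is in the spirit of Shelah's preservation theorems \cite[Chapter~XVIII]{Shelah} and of Miyamoto's theorem on preserving a Souslin tree \cite{Miyamoto}.

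\begin{theorem}\label{iteration}
Suppose that $\langle\mathbb P_\alpha,\dot{\mathbb Q}_\beta\mid\alpha\le\delta,\ \beta<\delta\rangle$ is a countable support iteration in which every iterand is forced to be tame.

Then $\mathbb P_\delta$ is tame.
\end{theorem}
\begin{proof}
Let $\chi$ be a regular cardinal that is large relative to $\mathbb P_\delta$ and is forced to be large enough for each iterand.
Let $a\in H_\chi$ code the iteration, together with a sequence of names for the parameters that witness the tameness of the iterands at $\chi$.
Fix $M$, $F$ and $k$ as in Definition~\ref{deftame}.
For $\alpha\le\delta$ in $M$, call $q\in\mathbb P_\alpha$ \emph{good} if it is $(M,\mathbb P_\alpha)$-generic and forces that $k$ is unbounded over $M[\dot G_\alpha]$.
The theorem follows from the case $(\alpha,\beta)=(0,\delta)$ of the next claim, since any extension of a good condition is good.

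\begin{claim}
Suppose that $\alpha\le\beta\le\delta$ are in $M$, $q\in\mathbb P_\alpha$ is good, and $\dot p$ is a $\mathbb P_\alpha$-name such that $q$ forces that $\dot p\in\mathbb P_\beta\cap M$ and $\dot p\restriction\alpha\in\dot G_\alpha$.

Then there is a good $q^+\in\mathbb P_\beta$ such that $q^+\restriction\alpha=q$ and $q^+\Vdash\dot p\in\dot G_\beta$.
\end{claim}
\begin{proof}
We argue by induction on $\beta$, and may assume that $\alpha<\beta$.

$\blacktriangleright$ Suppose that $\beta=\gamma+1$. By the induction hypothesis, extend $q$ to a good $q'\in\mathbb P_\gamma$ with $q'\restriction\alpha=q$ that forces $\dot p\restriction\gamma\in\dot G_\gamma$.
Let $G_\gamma$ be generic, with $q'\in G_\gamma$, and let $p$ be the value of $\dot p$.
Then $M[G_\gamma]\prec H_\chi^{V[G_\gamma]}$, the function $k$ is unbounded over $M[G_\gamma]$, and the interpretation of $p(\gamma)$ is in $M[G_\gamma]$.
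By the tameness of $\mathbb Q_\gamma$, the latter has an $(M[G_\gamma],\mathbb Q_\gamma)$-generic extension that keeps $k$ unbounded.
Obtain $q^+$ by appending to $q'$ a name for such an extension.

$\blacktriangleright$ Suppose that $\beta$ is a limit ordinal. Let $\langle\alpha_n\mid n<\omega\rangle$ be increasing and cofinal in $M\cap\beta$, with $\alpha_0=\alpha$.
Let $\langle D_n\mid n<\omega\rangle$ list the dense open subsets of $\mathbb P_\beta$ in $M$,
and let $\langle\dot g_n\mid n<\omega\rangle$ list the $\mathbb P_\beta$-names in $M$ for functions from $F$ to $\omega$.
Starting with $q_0=q$ and $\dot p_0=\dot p$, we construct good conditions $q_n\in\mathbb P_{\alpha_n}$ and $\mathbb P_{\alpha_n}$-names $\dot p_n$ such that:
\begin{itemize}
\item[(a)] $q_{n+1}\restriction\alpha_n=q_n$;
\item[(b)] $q_n$ forces that $\dot p_n\in\mathbb P_\beta\cap M$ and $\dot p_n\restriction\alpha_n\in\dot G_{\alpha_n}$;
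\item[(c)] $q_{n+1}$ forces that $\dot p_{n+1}$ is an extension of $\dot p_n$ in $D_n$, and that for some $y\in F\cap M$, the condition $\dot p_{n+1}$ forces $\dot g_n(y)<k(y)$ over $V$.
\end{itemize}

Given $q_n$ and $\dot p_n$, let $G_{\alpha_n}$ be generic, with $q_n\in G_{\alpha_n}$, and let $p_n$ be the value of $\dot p_n$.
By genericity, for every $y\in F$, there is $p^y\le p_n$ in $D_n$ such that $p^y\restriction\alpha_n\in G_{\alpha_n}$ and $p^y$ decides $\dot g_n(y)$, say to be $g(y)$.
Choose the function $y\mapsto(p^y,g(y))$ inside $M[G_{\alpha_n}]$.
As $q_n$ is good, there is $y\in F\cap M$ with $g(y)<k(y)$, and then $p^y\in M[G_{\alpha_n}]\cap V=M$.
Let $\dot p_{n+1}$ be a $\mathbb P_{\alpha_n}$-name for this $p^y$.
To get $q_{n+1}$, apply the induction hypothesis at $\alpha_{n+1}$ to $q_n$ and $\dot p_{n+1}\restriction\alpha_{n+1}$.

Let $q^+\in\mathbb P_\beta$ be $\bigcup_{n<\omega}q_n$, padded with trivial coordinates.
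Suppose that $G_\beta$ is generic, with $q^+\in G_\beta$, and let $p_n$ be the value of $\dot p_n$.
By (b) and (c), $p_n\restriction\alpha_{n'}\in G_{\alpha_{n'}}$ for all $n'\ge n$.
The support of $p_n$ is a countable element of $M$, so it is included in $\sup_{n'}\alpha_{n'}$.
Exactly as in the proof for properness, it follows that $p_n\in G_\beta$.
By (c), then, $G_\beta$ meets $D_n\cap M$ for every $n$, and $k$ is unbounded over $M[G_\beta]$. So $q^+$ is as sought.
\end{proof}
This proves the theorem.
\end{proof}

\section{A model with no generalized Souslin lines}\label{model}

\subsection{Small spaces}
To arrange the hypothesis of Corollary~\ref{small}, we must also handle trees that have uncountable chains.
Here we follow the method of Baumgartner \cite{Baumgartner} and Todor\v{c}evi\'c \cite{Tod}, which rests on a lemma going back to Mitchell.

\begin{fact}[\cite{Mitchell}; see also \cite{Hamkins}]\label{mitchell}
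Suppose that $V'$ is obtained from $V$ by adding a Cohen real and then forcing with a $\sigma$-closed poset.
If $T\in V$ is a tree of height $\le\omega_1$, then every uncountable path through $T$ in $V'$ belongs to $V$.
\end{fact}

\begin{lemma}\label{step}
Suppose that $\mu\ge2^{\aleph_1}$, and that $V'$ is obtained from $V$ by adding a Cohen real and then forcing with $\col(\omega_1,\mu)$.

Then, in $V'$, there is a tree $S$ of size $\le\aleph_1$ with no uncountable chains that satisfies the following.
In any extension of $V'$ in which $S$ is special, every splitting tree from $V$ whose underlying set is a subset of $\omega_1$ has a special cofinal subset.
\end{lemma}
\begin{proof}
Let $T\in V$ be a splitting tree whose nodes are countable ordinals. Let
\[
T'=\{t\in T\mid t\text{ is the least ordinal in }\{s\in T\mid t\le_T s\}\}.
\]
Then $T'$ is cofinal in $T$, and hence is a splitting tree.
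If $s<_T t$ are both in $T'$, then $s<t$ as ordinals. So $T'$ has height $\le\omega_1$.

Work in $V'$. By Fact~\ref{mitchell}, $T'$ has at most $\aleph_1$ many uncountable paths. Enumerate them as $\langle b_\eta\mid\eta<\theta\rangle$, where $\theta\le\omega_1$.

\begin{claim}
Every $t\in T'$ has an extension $s_t\in T'$ that lies on no $b_\eta$ with $\eta<t$.
\end{claim}
\begin{proof}
Let $\mathcal B=\{b_\eta\mid\eta<\min\{t,\theta\}\}$. We may assume that $t\in b$ for some $b\in\mathcal B$.
Two distinct uncountable paths through $T'$ have a countable intersection, and $\mathcal B$ is countable.
So there is $s\in b$ above $t$ that lies on no other member of $\mathcal B$.
Of two incomparable extensions of $s$ in $T'$, at least one is not in $b$. As paths are downward-closed, it lies on no member of $\mathcal B$.
\end{proof}

The set $S_T=\{s_t\mid t\in T'\}$ is cofinal in $T$. It has a countable intersection with every $b_\eta$, and hence it has no uncountable chains.
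Finally, let $S$ be the disjoint sum of the trees $S_T$, over all $T$ as above. There are at most $\mu$ many summands, and $|\mu|=\aleph_1$ in $V'$.
\end{proof}

From now on, let $\kappa$ be supercompact. Let $\mathbb P$ be a countable support iteration of length $\kappa$ that is divided into consecutive blocks of three steps.
The $\alpha^{\text{th}}$ block consists of:
\begin{enumerate}
\item adding a Cohen real;
\item forcing with $\col(\omega_1,\mu)$, where $\mu=\max\{2^{\aleph_1},|\alpha|\}$ is computed at the beginning of the block;
\item forcing with $\mathbb S(S)$, where $S$ is given by Lemma~\ref{step} for the preceding two steps, and its underlying set is taken to be a subset of $\omega_1$.
\end{enumerate}
By Lemma~\ref{easy} and Theorem~\ref{specializing}, all iterands are tame.
As they are proper and of size $<\kappa$, and $\kappa$ is inaccessible, $\mathbb P$ is proper and $\kappa$-cc, and we may assume that $\mathbb P\s V_\kappa$ (see \cite{Abraham}).
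Let $G$ be $\mathbb P$-generic over $V$. The first two steps of the blocks ensure that $2^{\aleph_0}=\aleph_2=\kappa$ in $V[G]$.

\begin{lemma}\label{smallinmodel}
In $V[G]$, every perfect GO-space of size $\le\aleph_1$ has a $\sigma$-closed-discrete dense subset.
\end{lemma}
\begin{proof}
By the $\kappa$-cc, every splitting tree on a subset of $\omega_1$ is already present at the beginning of some block. At the end of that block, it has a special cofinal subset.
Now appeal to Corollary~\ref{small}.
\end{proof}

\subsection{Large spaces}

\begin{proof}[Proof of Theorem~\ref{main}]
Towards a contradiction, suppose that in $V[G]$, $X$ is a perfect GO-space with no $\sigma$-closed-discrete dense subset.
By Lemma~\ref{smallinmodel}, we may assume that the underlying set of $X$ is a cardinal $\lambda\ge\kappa$.
Let $<_X$ denote the order of $X$, and fix a scheme $U$ for $X$.

In $V$, fix an elementary embedding $j:V\rightarrow N$ with critical point $\kappa$ such that $j(\kappa)>\lambda$ and ${}^\lambda N\s N$.
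As $\mathbb P$ is $\kappa$-cc, $N[G]$ is closed under $\lambda$-sequences in $V[G]$.
So $N[G]$ contains $<_X$, $U$, and every countable sequence of subsets of $\lambda$ from $V[G]$.
Therefore, in $N[G]$ as well, $X$ is a perfect GO-space with no $\sigma$-closed-discrete dense subset.

In $N$, $j(\mathbb P)$ is a countable support iteration of tame forcings, and its first $\kappa$ steps form $\mathbb P$.
By the factor lemma for countable support iterations of proper forcings (see \cite[\S5]{Baumgartner}),
the quotient $j(\mathbb P)/G$ is equivalent, in $N[G]$, to the countable support iteration $\mathbb R$ of the remaining iterands.
By Theorem~\ref{iteration}, $\mathbb R$ is tame in $N[G]$.

Work in $N[G]$. Let $\chi$ be large enough, and let $a\in H_\chi$ witness the tameness of $\mathbb R$.
By Lemma~\ref{far}, there are a countable $M\prec H_\chi$ with $X,U,\mathbb R,a\in M$, a point $x$ captured by $M$, and some $n^*<\omega$, such that
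\[
U(x,n^*)\cap M=\emptyset.
\]
Then $k_x$ is unbounded over $M$. So we may fix an $(M,\mathbb R)$-generic condition $q$ forcing that $k_x$ remains unbounded.

Let $H$ be $\mathbb R$-generic over $V[G]$, with $q\in H$. As $j$ fixes the conditions of $\mathbb P$, it lifts to an elementary embedding $j:V[G]\rightarrow N[G][H]$.
In $N[G][H]$, let $X^*$ denote the ordered set $(\lambda,<_X)$, with the topology generated by the sets $U(y,n)$.

\setcounter{claim}{0}
\renewcommand{\theclaim}{\ref*{main}.\arabic{claim}}
\begin{claim}
In $N[G][H]$, $X^*$ is a GO-space with a $\sigma$-closed-discrete dense subset, and $U$ is a scheme for it.
\end{claim}
\begin{proof}
Work in $N[G][H]$, and recall that $j\restriction\lambda\in N$.
By elementarity, $j(X)$ is a perfect GO-space, and $j(U)$ is a scheme for it.
The map $j\restriction\lambda$ is order-preserving from $(\lambda,<_X)$ to $j(X)$, and for all $y<\lambda$ and $n<\omega$,
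\[
j(U)(j(y),n)\cap j[\lambda]=j[U(y,n)].
\]
So $j\restriction\lambda$ is both an order-isomorphism and a homeomorphism from $X^*$ onto the subspace $j[\lambda]$ of $j(X)$.
It follows that $X^*$ is a perfect GO-space, and that $U$ is a scheme for it.
As $\lambda<j(\kappa)=\aleph_2$, the space $X^*$ has size $\le\aleph_1$.
By elementarity, the conclusion of Lemma~\ref{smallinmodel} holds in $N[G][H]$, so we are done.
\end{proof}

Now, $M[H]$ is a countable elementary submodel of $H_\chi^{N[G][H]}$. It contains $<_X$ and $U$, and hence also $X^*$.
By the choice of $q$, we have $\lambda\cap M[H]=\lambda\cap M$, and $k_x$ is unbounded over $M[H]$. That is, $M[H]$ captures the point $x$ of $X^*$.
By the claim and Lemma~\ref{near}, $x$ is in the closure of $\lambda\cap M[H]$.
But $U(x,n^*)$ is a neighborhood of $x$ that is disjoint from this set. This is a contradiction.
\end{proof}

We have not determined the consistency strength of the conclusion of Theorem~\ref{main}.
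Also, the hypothesis of Corollary~\ref{small} fails under the continuum hypothesis, as witnessed by the tree ${}^{<\omega_1}2$.

\begin{Q}
What is the consistency strength of the assertion that every perfect GO-space has a $\sigma$-closed-discrete dense subset?
Is this assertion consistent with the continuum hypothesis?
\end{Q}

\begin{thebibliography}{99}

\bibitem{Abraham}
Uri Abraham.
\newblock Proper forcing.
\newblock In {\em Handbook of set theory}, pages 333--394. Springer, 2010.

\bibitem{Baumgartner}
James~E. Baumgartner.
\newblock Iterated forcing.
\newblock In {\em Surveys in set theory}, volume~87 of {\em London Math. Soc. Lecture Note Ser.}, pages 1--59. Cambridge University Press, 1983.

\bibitem{BMR}
J.~Baumgartner, J.~Malitz, and W.~Reinhardt.
\newblock Embedding trees in the rationals.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 67:1748--1753, 1970.

\bibitem{BL84}
Harold Bennett and David Lutzer.
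\newblock Generalized ordered spaces with capacities.
\newblock {\em Pacific J. Math.}, 112:11--19, 1984.

\bibitem{BL02}
Harold Bennett and David Lutzer.
\newblock Recent developments in the topology of ordered spaces.
\newblock In {\em Recent progress in general topology II}. North-Holland, 2002.

\bibitem{BL07}
Harold Bennett and David Lutzer.
\newblock Selected ordered space problems.
\newblock In {\em Open problems in topology II}. Elsevier, 2007.

\bibitem{BR}
Ari~M. Brodsky and Assaf Rinot.
\newblock Reduced powers of Souslin trees.
\newblock {\em Forum Math. Sigma}, 5:e2, 2017.

\bibitem{CZ}
David Chodounsk\'y and Jind\v{r}ich Zapletal.
\newblock Why Y-c.c.
\newblock {\em Ann. Pure Appl. Logic}, 166:1123--1149, 2015.

\bibitem{DTW}
Alan Dow, Franklin~D. Tall, and William Weiss.
\newblock New proofs of the consistency of the normal Moore space conjecture I.
\newblock {\em Topology Appl.}, 37:33--51, 1990.

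\bibitem{GMS}
Martin Goldstern, Diego~A. Mej\'{\i}a, and Saharon Shelah.
\newblock The left side of Cicho\'n's diagram.
\newblock {\em Proc. Amer. Math. Soc.}, 144:4025--4042, 2016.

\bibitem{Hamkins}
Joel~D. Hamkins.
\newblock Extensions with the approximation and cover properties have no new large cardinals.
\newblock {\em Fund. Math.}, 180:257--277, 2003.

\bibitem{Miller}
Arnold~W. Miller.
\newblock Some properties of measure and category.
\newblock {\em Trans. Amer. Math. Soc.}, 266:93--114, 1981.

\bibitem{Mitchell}
William Mitchell.
\newblock Aronszajn trees and the independence of the transfer property.
\newblock {\em Ann. Math. Logic}, 5:21--46, 1972.

\bibitem{Miyamoto}
Tadatoshi Miyamoto.
\newblock $\omega_1$-Souslin trees under countable support iterations.
\newblock {\em Fund. Math.}, 142:257--261, 1993.

\bibitem{Qiao}
Yuan-Qing Qiao.
\newblock Martin's axiom does not imply perfectly normal non-archimedean spaces are metrizable.
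\newblock {\em Proc. Amer. Math. Soc.}, 129, 2001.

\bibitem{QT}
Yuan-Qing Qiao and Franklin~D. Tall.
\newblock Perfectly normal non-metrizable non-Archimedean spaces are generalized Souslin lines.
\newblock {\em Proc. Amer. Math. Soc.}, 131:3929--3936, 2003.

\bibitem{Shelah}
Saharon Shelah.
\newblock {\em Proper and improper forcing}.
\newblock Springer, second edition, 1998.

\bibitem{Shi}
Wei-Xue Shi.
\newblock Perfect GO-spaces which have a perfect linearly ordered extension.
\newblock {\em Topology Appl.}, 81:23--33, 1997.

\bibitem{ST}
R.~M. Solovay and S.~Tennenbaum.
\newblock Iterated Cohen extensions and Souslin's problem.
\newblock {\em Ann. of Math. (2)}, 94:201--245, 1971.

\bibitem{Tall}
Franklin~D. Tall.
\newblock Problems I and my students couldn't solve.
\newblock {\em Topology Proceedings}.

\bibitem{Tod}
Stevo Todor\v{c}evi\'c.
\newblock Some consequences of $\mathrm{MA}+\neg\mathrm{wKH}$.
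\newblock {\em Topology Appl.}, 12:187--202, 1981.

\end{thebibliography}

\end{document}
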